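# On the monotonicity of discrete entropy for random walks on arbitrary groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $S_n=X_1\cdots X_n$ be a random walk on a group, not necessarily abelian. We show that
$$H(S_{n+1})\ge H(S_n)+\frac{d}{2n}\log 2-o(1),$$
where $o(1)$ vanishes as the entropy of $X_1$ modulo every finite-by-nilpotent subgroup of Hirsch length less than $d$ tends to infinity. No regularity of the law of $X_1$ is assumed. For $n\ge2$ the constant is smaller than the Euclidean constant $\frac d2\log\frac{n+1}{n}$, and it is optimal whenever $n$ divides $d$. The bound follows from an entropy power inequality which holds in every group with the optimal dimension. The same method gives a Brunn–Minkowski inequality for finite subsets of any group, and with it the optimal bound on the Hirsch length in the Breuillard–Green–Tao theorem. Finally, we show that Tao's monotonicity conjecture, recently proved for torsion-free abelian groups, is false in the Klein bottle group. A torsion-free CAT(0) group satisfies it exactly when it does not contain that group.

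## 1 Introduction

### 1.1 Monotonicity of entropy

Write $h$ for differential entropy and $h_2(\lambda)=-\lambda\log\lambda-(1-\lambda)\log(1-\lambda)$. One form of the Entropy Power Inequality (EPI) of Shannon and Stam [22] says that, for independent real random variables $U,V$ with densities and $0<\lambda<1$,
$$h(U+V)\ge\lambda h(U)+(1-\lambda)h(V)+\tfrac12h_2(\lambda).\tag{1}$$
Artstein, Ball, Barthe and Naor [1] proved that the partial sums $S_n$ of i.i.d. random vectors in $\mathbb R^d$ satisfy
$$h(S_{n+1})\ge h(S_n)+\frac d2\log\frac{n+1}{n}.\tag{2}$$
Madiman and Barron [18] extended this to general subset sums.

For the Shannon entropy $H$, Tao [24] conjectured that i.i.d. sums in a torsion-free abelian group satisfy
$$H(S_{n+1})\ge H(S_n)+\frac12\log\frac{n+1}{n}-o(1)\qquad\text{as }H(X_1)\to\infty,\tag{3}$$
and he proved the case $n=1$. Gavalakis [8] established (3) for log-concave laws on $\mathbb Z$. Fradelizi, Gavalakis and Rapaport [7] obtained the constant $\frac d2$ on $\mathbb Z^d$ for a class of regular laws, which includes log-concave laws with an almost isotropic extension. Their result was extended to subset sums in [6]. Liu has now proved the conjecture.

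**Theorem 1** ([17]). *For each $n$, inequality (3) holds uniformly over finitely supported laws on torsion-free abelian groups.*

Wang [25] proved the discrete analogue of (1) for $\lambda=\frac12$ and non-identical summands, in torsion-free abelian groups and prime cyclic groups. See also [9] for prime fields and [10] for compact groups.

The proof of (2) compares $S_{n+1}$ with all the sums that omit one term. In a non-abelian group, $S_{n+1}$ is in general not a function of the omitted term and the product of the others. It is therefore unclear what replaces (2) and (3) for a general random walk, and what replaces the dimension $d$. These are the questions studied here.

### 1.2 Main results and paper outline

Throughout, $G$ is a group, $X_1,X_2,\dots$ are i.i.d. copies of a $G$-valued random variable $X$, and $S_n=X_1\cdots X_n$. For a subgroup $\Gamma$, we regard the cosets $X\Gamma$ and $\Gamma X$ as random variables.

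**Definition 2.** Let $\mathcal N_d(G)$ be the family of finitely generated finite-by-nilpotent subgroups of $G$ of Hirsch length less than $d$. We set
$$H_{[d]}(X)=\inf_{\Gamma\in\mathcal N_d(G)}H(X\Gamma).$$

Thus $H_{[d]}(X)$ is large when $X$ is genuinely at least $d$-dimensional. If $G$ is torsion-free, then $H_{[1]}=H$. On $\mathbb Z^d$, $H_{[d]}(X)$ is the least entropy of a nonzero integer linear form in $X$, and it tends to infinity under the hypotheses of [7].

Let $\ell:[1,\infty)\to\mathbb R$ be the function which equals $\log$ at the integers and is affine between them. Our first main result gives the form of (2) that is valid in all groups.

**Theorem 3.** *Let $d\ge1$ and $m>n\ge1$. Uniformly over all groups, as $H_{[d]}(X)\to\infty$,*
$$H(S_m)\ge H(S_n)+\frac d2\,\ell\Bigl(\frac mn\Bigr)-o(1).\tag{4}$$
*In particular,*
$$H(S_{n+1})\ge H(S_n)+\frac{d}{2n}\log2-o(1).\tag{5}$$
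*If $n$ divides $d$, there is a torsion-free group and a sequence of laws on it, with $H_{[d]}(X)\to\infty$, for which (4) is an asymptotic equality for every $m>n$.*

For large $n$, the constant in (5) is about $\log 2$ times the constant in (2). So the Euclidean constant fails at leading order, and Theorem 3 identifies the correct one. In contrast, the EPI holds with no loss.

**Theorem 4.** *For every $d\ge1$ and $0<\varepsilon<\frac12$ there is $C=C(d,\varepsilon)$ such that any independent random variables $X,Y$ in any group $G$ satisfy*
$$e^{2H(XY)/d}\ge(1-\varepsilon)\bigl(e^{2H(X)/d}+e^{2H(Y)/d}\bigr),\tag{6}$$
*unless there is $\Gamma\in\mathcal N_d(G)$ with $H(X\Gamma)\le C$ and $H(\Gamma Y)\le C$.*

There is a counterpart for sets.

**Theorem 5.** *For every $d\ge1$ and $0<\varepsilon<\frac12$ there is $C=C(d,\varepsilon)$ such that any finite nonempty subsets $A,B$ of any group $G$ satisfy*
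$$|AB|^{1/d}\ge(1-\varepsilon)\bigl(|A|^{1/d}+|B|^{1/d}\bigr),\tag{7}$$
*unless there is $\Gamma\in\mathcal N_d(G)$ such that $A$ is covered by $C$ left cosets of $\Gamma$ and $B$ by $C$ right cosets of $\Gamma$.*

In particular, a set with $|A^2|\le K|A|$ is covered by $O_K(1)$ cosets of a finite-by-nilpotent group of Hirsch length at most $\log_2K$. Breuillard, Green and Tao [3], whose theorem we use, bound the rank by a constant multiple of $\log K$. The threshold $2^d$ is the one in the abelian Freiman–Bilu theorem [2, 11]. For Brunn–Minkowski inequalities in non-abelian Lie groups, see [13, 16]. Theorems 4 and 5 are sharp in every torsion-free nilpotent group (Remark 11).

We now return to (3). Say that a torsion-free group *satisfies Tao's inequality* if (3) holds on it for every $n$. The *Klein bottle group* is the torsion-free group $\langle s,t\mid tst^{-1}=s^{-1}\rangle$.

**Theorem 6.**
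1. *There is an absolute constant $C$ such that, in any group, $H_{[2]}(X)>C$ implies $H(S_{n+1})>H(S_n)+\frac12\log\frac{n+1}{n}$ for all $n\ge1$.*
2. *In the Klein bottle group, (3) is false for every even $n$.*
3. *Every torsion-free hyperbolic group satisfies Tao's inequality. A torsion-free CAT(0) group satisfies it if and only if it has no subgroup isomorphic to the Klein bottle group.*

The proofs rest on two propositions. The first says that bounded entropy growth produces a chain of subgroups such that $X$ is spread out along every infinite step of the chain.

**Proposition 7.** *For all $K,\eta>0$ there is $c>0$ with the following property. Let $X,Y$ be independent with $H(XY)\le\min\{H(X),H(Y)\}+K$. Then there are subgroups $\Gamma_0\le\Gamma_1\le\dots\le\Gamma_s=\Gamma$, all normal in $\Gamma$, with $\Gamma_0$ finite and each $\Gamma_i/\Gamma_{i-1}$ cyclic and central in $\Gamma/\Gamma_{i-1}$, such that:*
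1. *$\mathbb P(X\in x\Gamma)\ge c$ and $\mathbb P(Y\in\Gamma y)\ge c$ for some $x,y\in G$;*
2. *whenever $\Gamma_i/\Gamma_{i-1}$ is infinite,*
$$\sum_{w\in G/\Gamma_i}\ \max_{w'\in G/\Gamma_{i-1},\ w'\subset w}\mathbb P(X\in w')\le\eta.$$

The second is a weighted form of the inequalities of Tao [24] and Wang [25] on the integers. We include a short proof for completeness.

**Proposition 8.** *For all $\varepsilon,\eta>0$ there is $H_0$ such that, if $a,b$ are independent and integer valued, $H(a)\ge H_0$ and $\varepsilon\le\lambda\le1-\varepsilon$, then*
$$H(a+b)\ge\lambda H(a)+(1-\lambda)H(b)+\tfrac12h_2(\lambda)-\eta.$$

In Section 2 we deduce Theorems 3, 4 and 5 from these propositions, by showing that the gains along the steps of the chain add up. The propositions are proved in Section 3 and Theorem 6 in Section 4. Section 5 discusses what remains open.

### 1.3 Notations and definitions

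All discrete random variables take finitely many values, and logarithms are natural. The law of $U$ is denoted by $P_U$.

**Mutual information.** If $X,Y$ are independent, then
$$I(X;XY)=H(XY)-H(Y),\qquad I(Y;XY)=H(XY)-H(X).$$
For $0<\lambda<1$ we put
$$\delta_\lambda(X,Y)=H(XY)-\lambda H(X)-(1-\lambda)H(Y)=\lambda I(Y;XY)+(1-\lambda)I(X;XY)\ge0.$$
For any $U,V$ and any $\{0,1\}$-valued $J$, the chain rule gives
$$I(U;V)\ge I(U;V\mid J)-H(J)\ge\mathbb P(J=1)\,I(U;V\mid J=1)-H(J).\tag{8}$$

**Increments.** We write $\Delta_n(X)=H(S_{n+1})-H(S_n)=I(X_1;S_{n+1})$. By data processing, $\Delta_n(X)$ is non-increasing in $n$, as in [14], and it does not increase under homomorphisms. Conditioning on all the steps but one shows that, for every subgroup $\Gamma$,
$$H(S_n\Gamma)\ge H(X\Gamma),\qquad H(\Gamma S_n)\ge H(\Gamma X).\tag{9}$$

**Groups.** A group is *finite-by-nilpotent* if it has a finite normal subgroup with nilpotent quotient. If it is finitely generated, its *Hirsch length* is the number of infinite factors in any subnormal series with finite or cyclic factors. A *CAT(0) group* is a group acting properly and cocompactly by isometries on a proper CAT(0) space.

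**Discrete Gaussians.** Let $\gamma_\sigma$ be the law on the integers $|k|\le\sigma^2$ proportional to $e^{-k^2/2\sigma^2}$. As $\sigma\to\infty$, its variance is $(1+o(1))\sigma^2$, its entropy is $\frac12\log(2\pi e\sigma^2)+o(1)$, and its largest atom is $O(1/\sigma)$. Every integer valued $a$ satisfies
$$H(a)\le\tfrac12\log\bigl(2\pi e(\operatorname{Var}a+\tfrac1{12})\bigr).\tag{10}$$

## 2 Proofs of main results

In the next two lemmas $X$ and $Y$ are independent. The first converts mass on a single coset into a bound on entropy.

**Lemma 9.** *For every subgroup $M$ and all $x,y\in G$,*
$$\mathbb P(Y\in My)\,H(XM)\le I(X;XY)+\log2,\qquad\mathbb P(X\in xM)\,H(MY)\le I(Y;XY)+\log2.$$

*Proof.* Apply (8) with $J$ the indicator of $\{Y\in My\}$. This event is independent of $X$, and on it $XY$ determines $XM=XYy^{-1}M$. The second bound is symmetric. ∎

For a subgroup $M$, not necessarily normal, define
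$$D(M)=H(XY\mid XM,MY)-\lambda H(X\mid XM)-(1-\lambda)H(Y\mid MY).$$
Suppose that $M'\triangleleft M$, and fix a representative of each left and each right coset of $M$. For $w=xM$, let $a_w$ be the image in $M/M'$ of $x^{-1}X$ conditioned on $X\in w$. For $v=My$, let $b_v$ be the image of $Yy^{-1}$ conditioned on $Y\in v$. The following lemma is an entropic version of the way Young's inequality passes to subgroups and extensions [15, 21].

**Lemma 10.** *We have $\delta_\lambda(X,Y)\ge D(M)\ge0$. If $M'\triangleleft M$, then*
$$D(M)\ge D(M')+\sum_{w,v}\mathbb P(X\in w)\,\mathbb P(Y\in v)\,\delta_\lambda(a_w,b_v).$$

*Proof.* Given $MY$, the product $XY$ determines $XM$, which is independent of $MY$. Hence
$$H(XY)\ge H(XY\mid MY)=H(XM)+H(XY\mid XM,MY).$$
Symmetrically, $H(XY)\ge H(MY)+H(XY\mid XM,MY)$. Averaging these bounds with weights $\lambda$ and $1-\lambda$ gives $\delta_\lambda(X,Y)\ge D(M)$. Also, $D(M)$ is the average of $\delta_\lambda$ over the conditional laws given $(XM,MY)$, so it is nonnegative.

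Now condition on $X\in w=xM$ and $Y\in v=My$, and put $\alpha=x^{-1}X$ and $\beta=Yy^{-1}$. The image of $\alpha\beta$ in $M/M'$ is $a_wb_v$, so
$$H(\alpha\beta)\ge H(a_wb_v)+H(\alpha\beta\mid a_w,b_v).$$
On the other hand, $H(\alpha)=H(a_w)+H(\alpha\mid a_w)$ and $H(\beta)=H(b_v)+H(\beta\mid b_v)$. Knowing $(w,a_w)$ is equivalent to knowing $XM'$, and knowing $(v,b_v)$ is equivalent to knowing $M'Y$. Subtracting and averaging over $w,v$ gives the claim. ∎

*Proof of Theorem 4.* Write $N(X)=e^{2H(X)/d}$ and suppose that (6) fails. Let $\lambda=N(X)/(N(X)+N(Y))$. Since $N(XY)\ge\max\{N(X),N(Y)\}$, we have $\varepsilon<\lambda<1-\varepsilon$. Moreover,
$$\delta_\lambda(X,Y)=\frac d2\Bigl(h_2(\lambda)+\log\frac{N(XY)}{N(X)+N(Y)}\Bigr)<\frac d2\bigl(h_2(\lambda)-\varepsilon\bigr).\tag{11}$$
It follows that $I(X;XY)$ and $I(Y;XY)$ are at most $K=d/\varepsilon$.

Let $H_0$ be given by Proposition 8 with error $\varepsilon/8$. Choose $\eta$ so that $\sqrt\eta\le\min\{\varepsilon/8,e^{-H_0}\}$, and take the chain given by Proposition 7. Its top group $\Gamma$ is finitely generated and finite-by-nilpotent. By property 1 and Lemma 9, both $H(X\Gamma)$ and $H(\Gamma Y)$ are at most $(K+\log2)/c$. It remains to show that fewer than $d$ steps of the chain are infinite.

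Suppose that $\Gamma_i/\Gamma_{i-1}\cong\mathbb Z$, and form $a_w,b_v$ with $M=\Gamma_i$ and $M'=\Gamma_{i-1}$. Property 2 says that the largest atom of $a_w$ has average at most $\eta$. By Markov's inequality, with probability at least $1-\sqrt\eta$ over $w$ this atom is at most $\sqrt\eta$, and then $H(a_w)\ge H_0$. Since $\delta_\lambda\ge0$ for the remaining $w$, Lemma 10 and Proposition 8 give
$$D(\Gamma_i)-D(\Gamma_{i-1})\ge\Bigl(1-\frac\varepsilon8\Bigr)\Bigl(\frac12h_2(\lambda)-\frac\varepsilon8\Bigr)\ge\frac12h_2(\lambda)-\frac\varepsilon4.$$
At every step we have $D(\Gamma_i)\ge D(\Gamma_{i-1})$, and $D(\Gamma_0)\ge0$. If $d$ of the steps were infinite, we would get
$$\delta_\lambda(X,Y)\ge D(\Gamma)\ge\frac d2h_2(\lambda)-\frac{d\varepsilon}4,$$
contradicting (11). ∎

*Proof of Theorem 3.* Fix $\varepsilon$ and assume that $H_{[d]}(X)>C(d,\varepsilon)$. By (9), every $S_j$ has the same property. Theorem 4 then gives $N(S_{(k+1)n})\ge(1-\varepsilon)(N(S_{kn})+N(S_n))$, and by induction
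$$H(S_{kn})-H(S_n)\ge\frac d2\log k+\frac{dk}2\log(1-\varepsilon),\qquad k\ge1.$$
The sequence $m\mapsto H(S_m)$ is concave, so interpolating between consecutive multiples of $n$ proves (4). Since $\ell(1+\frac1n)=\frac{\log2}n$, we obtain (5).

For optimality, let $d=kn$ and split the coordinates of $\mathbb Z^d$ into $n$ blocks of size $k$. Let $\pi$ permute the blocks cyclically, and let $G=\mathbb Z^d\rtimes\mathbb Z$, where the generator $t$ of $\mathbb Z$ acts by $\pi$. This group is torsion-free. Take $X=\xi t$, where $\xi\in\mathbb Z^d$ has independent coordinates, with law $\gamma_{\sigma^2}$ in the first block and $\gamma_\sigma$ in the others.

If $\Gamma\in\mathcal N_d(G)$, then $\Gamma\cap\mathbb Z^d$ has rank less than $d$. So each event $\{X\in x\Gamma\}$ confines $\xi$ to an affine hyperplane and has probability $O(1/\sigma)$. Hence $H_{[d]}(X)\to\infty$ as $\sigma\to\infty$.

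We have
$$S_m=(\xi_1+\pi\xi_2+\dots+\pi^{m-1}\xi_m)\,t^m,$$
and the vector in brackets has independent coordinates. For $m=n$, each coordinate contains one summand of law $\gamma_{\sigma^2}$. Therefore $H(S_n)\ge\frac d2\log(2\pi e\sigma^4)-o(1)$.

For $m=qn+r$ with $q\ge1$ and $0\le r<n$, exactly $rk$ coordinates contain $q+1$ such summands, and the others contain $q$. The remaining summands have variance $O(\sigma^2)$. By (10),
$$H(S_m)\le\frac d2\log(2\pi e\sigma^4)+\frac k2\bigl(r\log(q+1)+(n-r)\log q\bigr)+o(1).$$
The middle term equals $\frac d2\ell(m/n)$, which completes the proof. ∎

The constant $\log2$ also arises by comparing blocks of lengths $n$ and $2n$ in Sadov's bound for cyclic sums [20]. That problem suggested looking at cyclic shifts.

**Remark 11.** Let $\Gamma\le G$ be any finitely generated torsion-free nilpotent group of Hirsch length $d$. In Mal'cev coordinates $\Gamma\cong\mathbb Z^d$, the $j$-th coordinate of a product is $k_j+k_j'$ plus a polynomial in the earlier coordinates of the two factors. Let $E$ exceed the degrees of these polynomials and put $\sigma_j=\sigma^{E^j}$. Give $X$ independent coordinates with laws $\gamma_{\sigma_j}$, and let $X'$ be an independent copy.

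The polynomial terms have variance $o(\sigma_j^2)$, so (10) gives $H(XX')\le H(X)+\frac d2\log2+o(1)$. If $M\in\mathcal N_d(G)$, then $M$ has trivial image in some factor of the Mal'cev series. On a left coset of $M$, the corresponding coordinate is then determined by the earlier ones. Hence $H_{[d]}(X)\to\infty$.

Thus $1-\varepsilon$ cannot be replaced by a constant greater than $1$ in (6), and every such $\Gamma$ occurs as an exception in dimension $d+1$. The boxes $\{|k_j|\le\sigma_j\}$ show the same for (7).

For Theorem 5 we need a discrete Prékopa–Leindler inequality.

**Lemma 12.** *Let $f,g\ge0$ be finitely supported on a group $Q$, and let $u(z)=\max_{z_1z_2=z}f(z_1)^\lambda g(z_2)^{1-\lambda}$. Then $\sum u\ge(\sum f)^\lambda(\sum g)^{1-\lambda}$. If $Q=\mathbb Z$, then also*
$$\sum u\ge e^{h_2(\lambda)}\Bigl(\sum f-\max f\Bigr)^\lambda\Bigl(\sum g\Bigr)^{1-\lambda}.$$

*Proof.* By homogeneity, assume that $\max f=\max g=1$. For $0\le\tau<1$, the set $\{u>\tau\}$ contains the product of the nonempty sets $\{f>\tau\}$ and $\{g>\tau\}$. This product is at least as large as each factor, and in $\mathbb Z$ its size is at least the sum of their sizes minus one. Integrating in $\tau$ gives $\sum u\ge\max\{\sum f,\sum g\}$, and in $\mathbb Z$ it gives $\sum u\ge(\sum f-1)+\sum g$. We conclude using $\alpha+\beta\ge e^{h_2(\lambda)}\alpha^\lambda\beta^{1-\lambda}$. ∎

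*Proof of Theorem 5.* Suppose that (7) fails, and let $\lambda=|A|^{1/d}/(|A|^{1/d}+|B|^{1/d})$. Since $|AB|\ge\max\{|A|,|B|\}$, we have $\varepsilon<\lambda<1-\varepsilon$ and $|AB|\le\varepsilon^{-d}\min\{|A|,|B|\}$. Apply Proposition 7 to $X,Y$ uniform on $A,B$, with $K=d\log(1/\varepsilon)$ and $\eta=\varepsilon/d$.

Some right coset of $\Gamma$ contains at least $c|B|$ points of $B$. If $A$ meets $T$ left cosets of $\Gamma$, then $|AB|\ge Tc|B|$, so $T\le\varepsilon^{-d}/c$. The covering of $B$ is symmetric.

Suppose, for a contradiction, that there is a set $\mathcal I$ of $d$ indices $i$ with $\Gamma_i/\Gamma_{i-1}$ infinite. Put $g_i(\Gamma_iy)=|B\cap\Gamma_iy|$ and $f_0(x\Gamma_0)=|A\cap x\Gamma_0|$. For $w\in G/\Gamma_i$, define recursively
$$f_i(w)=\sum_{w'\subset w}f_{i-1}(w')-\mathbf 1_{\{i\in\mathcal I\}}\max_{w'\subset w}f_{i-1}(w'),$$
where $w'$ ranges over left cosets of $\Gamma_{i-1}$. Then $0\le f_i(w)\le|A\cap w|$, so property 2 gives $\sum f_s\ge(1-d\eta)|A|=(1-\varepsilon)|A|$.

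Let $d_i=|\mathcal I\cap\{1,\dots,i\}|$. We claim that, for all $x,y$,
$$\bigl|(A\cap x\Gamma_i)(B\cap\Gamma_iy)\bigr|\ge e^{d_ih_2(\lambda)}f_i(x\Gamma_i)^\lambda g_i(\Gamma_iy)^{1-\lambda}.\tag{12}$$
This is clear for $i=0$. For $i\ge1$, the set $x\Gamma_iy$ is partitioned into the sets $xz\Gamma_{i-1}y$ with $z\in\Gamma_i/\Gamma_{i-1}$. The part indexed by $z$ contains $(A\cap xz_1\Gamma_{i-1})(B\cap\Gamma_{i-1}z_2y)$ whenever $z_1z_2=z$. So (12) follows from the case $i-1$ and Lemma 12.

Put $\kappa=e^{dh_2(\lambda)}$, $\alpha=\max f_s$ and $\beta=\max g_s$. Fix $y$ with $g_s(\Gamma y)=\beta$. The sets $x\Gamma y$ are disjoint for distinct cosets $x\Gamma$, so (12) gives
$$|AB|\ge\kappa\beta^{1-\lambda}\sum f_s^\lambda\ge\kappa(\beta/\alpha)^{1-\lambda}(1-\varepsilon)|A|.$$
Symmetrically, $|AB|\ge\kappa(\alpha/\beta)^\lambda|B|$. The geometric mean of these bounds, with weights $\lambda$ and $1-\lambda$, is
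$$|AB|\ge(1-\varepsilon)^\lambda\kappa|A|^\lambda|B|^{1-\lambda}=(1-\varepsilon)^\lambda\bigl(|A|^{1/d}+|B|^{1/d}\bigr)^d.$$
This implies (7), a contradiction. Hence $\Gamma\in\mathcal N_d(G)$. ∎

## 3 Random variables with bounded entropy growth

### 3.1 Approximate groups

A *$K$-approximate group* is a finite symmetric set $\mathcal A$, containing the identity, such that $\mathcal A^2$ is covered by $K$ left translates of $\mathcal A$. It satisfies $|\mathcal A^5|\le K^4|\mathcal A|$. We use two known results. The first is the non-commutative Balog–Szemerédi–Gowers theorem.

**Theorem 13** ([23, Theorem 5.4]). *Let $A,B\subset G$ be finite and nonempty. Suppose that $ab=a'b'$ has at least $(|A||B|)^{3/2}/K$ solutions with $a,a'\in A$ and $b,b'\in B$. Then, for some $C=C(K)$, there are a $C$-approximate group $\mathcal A$ and $x_0,y_0\in G$ with*
$$|\mathcal A|\le C(|A||B|)^{1/2},\qquad|A\cap x_0\mathcal A|\ge|A|/C,\qquad|B\cap\mathcal Ay_0|\ge|B|/C.$$

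The second is the Breuillard–Green–Tao theorem. We spell out the part of their normal form that we need.

**Theorem 14** ([3, Theorem 2.10]). *Let $\mathcal A$ be a $K$-approximate group. For some $C_0=C_0(K)\ge2$ there are a finite subgroup $F$, elements $u_1,\dots,u_r$ normalizing $F$ with $r\le C_0$, and $L_1,\dots,L_r>0$ with the following properties. Let $P$ be the union of the cosets $wF$, over all words $w$ in which the letters $u_j^{\pm1}$ occur at most $L_j$ times for each $j$.*

(a) *$P\subset\mathcal A^4$ and $|\mathcal A|/C_0\le|P|\le C_0|F|\prod_j(2L_j+1)$.*

(b) *The cosets $u_1^{n_1}\cdots u_r^{n_r}F$ with $|n_j|\le L_j/C_0$ are distinct.*

(c) *For $i<j$, each commutator $[u_i^{\pm1},u_j^{\pm1}]$ is, modulo $F$, a word in $u_{j+1},\dots,u_r$ in which $u_k^{\pm1}$ occurs at most $C_0L_k/(L_iL_j)$ times.*

### 3.2 Construction of the chain

*Proof of Proposition 7.* In Steps 1 and 2, constants depend only on $K$.

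**Step 1: an approximate group.** Let $p,q,\nu$ be the mass functions of $X$, $Y$ and $S=XY$. Put
$$\iota_1=\log\frac{p(X)}{\nu(S)},\qquad\iota_2=\log\frac{q(Y)}{\nu(S)}.$$
Then $\mathbb E\iota_1=H(S)-H(X)\le K$ and $\mathbb Ee^{-\iota_1}\le\sum_{x,y}q(y)\nu(xy)=1$. Hence $\mathbb E|\iota_1|\le K+2$, and likewise for $\iota_2$.

With $L=20(K+2)$, the event $\mathcal E=\{|\iota_1|\le L,\ |\iota_2|\le L\}$ has probability at least $9/10$. Choose $y_*$ with $\mathbb P(\mathcal E\mid Y=y_*)\ge9/10$, and put $\theta=q(y_*)$. By independence, $|\log(p(X)/\theta)|\le2L$ with probability at least $9/10$. So, with probability at least $4/5$, the three numbers $p(X),q(Y),\nu(S)$ all lie in $[\theta e^{-4L},\theta e^{4L}]$.

Let $A,B,W$ be the sets on which $p,q,\nu$ respectively lie in this interval. Each has at most $e^{4L}/\theta$ elements, and at least $\frac45e^{-8L}\theta^{-2}$ pairs $(x,y)\in A\times B$ have $xy\in W$. Hence $|A|$ and $|B|$ are comparable to $1/\theta$. By Cauchy–Schwarz, the hypothesis of Theorem 13 holds with a constant depending only on $K$.

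We obtain an approximate group $\mathcal A$ and sets $A'=A\cap x_0\mathcal A$ and $B'=B\cap\mathcal Ay_0$. The sizes of $\mathcal A$, $A'$ and $B'$ are all comparable to $1/\theta$.

**Step 2: multiplying by elements of $\mathcal A^4$ costs bounded entropy.** Let $V$ be uniform on $B'$ and let $T$ take values in $\mathcal A^4$, with $X,V,T$ independent. We have $P_Y\ge c_1P_V$ for some $c_1>0$. Mutual information is nonnegative and concave in the input law, so
$$H(XV)-H(X)=I(V;XV)\le I(Y;XY)/c_1\le K/c_1.$$
Each of the pairs $(XV,V^{-1}T)$ and $(X,T)$ determines $XT$, and together they determine $(X,V,T)$. Submodularity therefore gives Ruzsa's triangle inequality
$$H(XT)\le H(XV)+H(V^{-1}T)-H(V).$$
Here $H(V^{-1}T)\le\log|\mathcal A^5|$ and $H(V)=\log|B'|$. Thus, for a constant $C_1$ that does not depend on $T$,
$$I(T;XT)=H(XT)-H(X)\le C_1.\tag{13}$$

**Step 3: the chain.** Apply Theorem 14 to $\mathcal A$. Fix $R\ge C_0$ with $(C_1+\log2)/\log R\le\eta$, and call an index $j$ *long* if $L_j\ge R$. List the $u_j$ with long indices, in decreasing order of index, as $v_1,\dots,v_s$. Put $\Gamma_i=\langle F,v_1,\dots,v_i\rangle$ and $\Gamma=\Gamma_s$.

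If $i<j$ are long and $u_k$ occurs in the word given by (c), then $L_k\ge L_iL_j/C_0\ge R$, so $k$ is long. Consequently $[v_{i'}^{\pm1},v_i^{\pm1}]\in\Gamma_{i-1}$ for $i'>i$. It follows that each $\Gamma_i$ is normal in $\Gamma$, and that $\Gamma_i/\Gamma_{i-1}$ is cyclic and central in $\Gamma/\Gamma_{i-1}$.

By (b) and (a),
$$|\mathcal A^4\cap\Gamma|\ge|F|\prod_{j\text{ long}}\frac{L_j}{C_0}\ge\frac{|P|}{C_0(3RC_0)^r}\ge\frac{|\mathcal A|}{C_0^2(3RC_0)^r}.$$
If $x_1,\dots,x_m\in\mathcal A$ lie in distinct left cosets of $\Gamma$, the sets $x_j(\mathcal A^4\cap\Gamma)$ are disjoint subsets of $\mathcal A^5$. So $\mathcal A$ meets only $O_{K,\eta}(1)$ left cosets of $\Gamma$ and, being symmetric, only that many right cosets. One left coset therefore contains a proportion of $A'$ that is bounded below in terms of $K$ and $\eta$. The same holds for one right coset and $B'$. Since $p$ on $A'$ and $q$ on $B'$ are comparable to $\theta$, property 1 follows.

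**Step 4: spreading along the infinite steps.** Suppose that $\Gamma_i/\Gamma_{i-1}$ is infinite, and identify it with $\mathbb Z$ through the generator $v_i$. Let $U$ be independent of $X$ and uniform on $\{0,\dots,\lfloor R\rfloor\}$. Then $T=v_i^U$ takes values in $P\subset\mathcal A^4$.

Form $a_w$ as in Lemma 10, with $M=\Gamma_i$ and $M'=\Gamma_{i-1}$. The coset $XT\Gamma_{i-1}$ determines $w=X\Gamma_i$, which is independent of $U$. Given $w$, knowing this coset is equivalent to knowing $a_w+U$. By (13) and data processing,
$$\sum_w\mathbb P(X\in w)\,I(U;a_w+U)=I(U;XT\Gamma_{i-1})\le C_1.$$
Lemma 9, applied in $\mathbb Z$ with the trivial subgroup, gives
$$I(U;a_w+U)\ge\max_k\mathbb P(a_w=k)\,\log R-\log2.$$
So the average of $\max_k\mathbb P(a_w=k)$ is at most $(C_1+\log2)/\log R\le\eta$. This is property 2. ∎

### 3.3 The entropy power inequality on the integers

As in [7, 8], we add continuous uniforms and apply (1). This requires the law of the sum to be almost invariant under some shift. We find such a shift by the sampling method of Croot and Sisask [5], combined with the soft covering estimate of Han and Verdú [12].

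*Proof of Proposition 8.* Put $S=a+b$. We may assume that $\delta_\lambda(a,b)\le1$, so that $I(a;S)$ and $I(b;S)$ are at most $K=1/\varepsilon$.

Call $(y_1,\dots,y_m)\in\mathbb Z^m$ *good* if $\|\frac1m\sum_jP_{a+y_j}-P_S\|_1\le\eta$. Let $b_1,\dots,b_m$ be i.i.d. copies of $b$, independent of $a$. We first show that they form a good tuple with probability at least $\frac12$, for some $m=m(K,\eta)$.

The variable $\iota=\log(P_a(a)/P_S(S))$ satisfies $\mathbb E\iota=I(b;S)\le K$ and $\mathbb Ee^{-\iota}\le1$. Hence $\mathbb P(\iota>\log L)\le(K+1)/\log L$ for $L>1$. Split $P_a(z-y)$ into two parts, according to whether or not it exceeds $LP_S(z)$. The large part contributes at most $2\,\mathbb P(\iota>\log L)$ to the expected $\ell^1$ distance. At each $z$, the empirical mean of the small part has variance at most $LP_S(z)^2/m$. Therefore
$$\mathbb E\Bigl\|\frac1m\sum_jP_{a+b_j}-P_S\Bigr\|_1\le\frac{2(K+1)}{\log L}+\sqrt{\frac Lm},$$
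where $P_{a+b_j}$ denotes the translate of $P_a$ by $b_j$. Choose $L$ and then $m$ to make this at most $\eta/2$, and use Markov's inequality.

Let $Z=(a+b_1,\dots,a+b_m)$. Its coordinates are independent given $a$, so $I(a;Z)\le mK$. Suppose that no two good tuples differ by a nonzero constant vector. Then $Z$ determines $a$ on the event that $(b_1,\dots,b_m)$ is good. This event is independent of $a$, so (8) gives $mK\ge\frac12H(a)-\log2$.

This is impossible if $H_0>2(mK+\log2)$. So two good tuples differ by $(t,\dots,t)$ for some integer $t\ge1$, and
$$\|P_{S+t}-P_S\|_1\le2\eta.\tag{14}$$

Write $a=\bar a+t\alpha$, $b=\bar b+t\beta$ and $S=\bar S+t\zeta$, with remainders in $\{0,\dots,t-1\}$. Let $U,V$ be independent uniforms on $[0,1)$, independent of $(a,b)$, and let $\xi=\lfloor U+V\rfloor$. Then $\xi$ is uniform on $\{0,1\}$. By (14), the laws of $S$ and $S+t$ have a common part of mass at least $1-\eta$, so
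$$H(S+t\xi)-H(S)=I(\xi;S+t\xi)\le\eta.$$
Every real $W$ with a density satisfies $h(W)\le H(\lfloor W\rfloor)$. Hence
$$h(\zeta+U+V\mid\bar S)\le H(\zeta+\xi\mid\bar S)=H(S+t\xi)-H(\bar S)\le H(S)-H(\bar S)+\eta.$$
On the other hand, conditioning on $(\bar a,\bar b)$ and applying (1) gives
$$h(\zeta+U+V\mid\bar S)\ge h\bigl((\alpha+U)+(\beta+V)\mid\bar a,\bar b\bigr)\ge\lambda H(a\mid\bar a)+(1-\lambda)H(b\mid\bar b)+\tfrac12h_2(\lambda).$$
Finally, $H(\bar S)\ge\lambda H(\bar a)+(1-\lambda)H(\bar b)$. Combining the last three bounds proves the proposition. ∎

## 4 Tao's inequality in non-abelian groups

### 4.1 Reduction to dimension one

*Proof of Theorem 6, part 1.* Suppose that $\Delta_n(X)\le\frac12\log\frac{n+1}n$ for some $n$. Since the increments do not increase,
$$H(S_{2n})-H(S_n)\le n\Delta_n(X)<\tfrac12.$$
As $e^{1/2}<1.8$, inequality (6) fails for two independent copies of $S_n$, with $d=2$ and $\varepsilon=\frac1{10}$. By Theorem 4 and (9), there are an absolute constant $C$ and $\Gamma\in\mathcal N_2(G)$ with
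$$H(X\Gamma)\le H(S_n\Gamma)\le C,\qquad H(\Gamma X)\le H(\Gamma S_n)\le C.\tag{15}$$
In particular, $H_{[2]}(X)\le C$. ∎

### 4.2 The Klein bottle group

The idea is that an odd perturbation of the Gaussian cancels in an alternating sum of even length, but not in one of odd length. Hermite perturbations are used for a related purpose in [19].

*Proof of Theorem 6, part 2.* Let $\phi$ be the standard Gaussian density. Choose a nonzero, odd, smooth, compactly supported $g$ with $\int xg(x)\phi(x)\,dx=0$. For small $\varepsilon>0$, the function $f=(1+\varepsilon g)\phi$ is a density with mean $0$ and variance $1$. Let $Y_i$ be i.i.d. with density $f$, and put $T_m=m^{-1/2}\sum_{i\le m}(-1)^{i-1}Y_i$.

The variable $-Y_i$ has density $(1-\varepsilon g)\phi$. Let $Z_i$ be independent standard Gaussians and $\bar Z=m^{-1/2}\sum_{i\le m}Z_i$. The density of $T_m$ relative to $\phi$ is
$$\mathbb E\Bigl[\prod_{i\le m}\bigl(1+(-1)^{i-1}\varepsilon g(Z_i)\bigr)\Bigm|\bar Z=x\Bigr]=1+\varepsilon\chi_mg_m(x)+O(\varepsilon^2),$$
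uniformly in $x$. Here $\chi_m=0$ for even $m$, $\chi_m=1$ for odd $m$, and $g_m(x)=\mathbb E[g(Z_1)\mid\bar Z=x]$. The $k$-th Hermite coefficient of $g_m$ is $m^{-k/2}$ times that of $g$, so $g_m\ne0$.

Since $T_m$ has mean $0$ and variance $1$, the difference $\frac12\log(2\pi e)-h(T_m)$ is its relative entropy with respect to $\phi$. Thus
$$h(T_m)=\frac12\log(2\pi e)-\frac{\varepsilon^2}2\chi_m\int g_m^2\phi+O(\varepsilon^3).$$
Fix an even $n$, and then $\varepsilon$ so small that $h(T_{n+1})<h(T_n)$.

Let $a_i$ be i.i.d. on the integers $|k|\le\sigma^2$, with law proportional to $f(k/\sigma)$, and let $X_i=s^{a_i}t$. Then
$$S_m=s^{a_1-a_2+\dots\pm a_m}\,t^m.$$
By Riemann summation, $\sigma\,\mathbb P(a_1-a_2+\dots\pm a_m=\lfloor\sigma x\rfloor)$ converges to the density of $\sqrt m\,T_m$ as $\sigma\to\infty$, and it is dominated by a fixed Gaussian function. Hence $H(S_m)=\log\sigma+h(\sqrt m\,T_m)+o(1)$. So $H(X_1)\to\infty$, while
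$$\Delta_n\longrightarrow\frac12\log\frac{n+1}n+h(T_{n+1})-h(T_n)<\frac12\log\frac{n+1}n.\qquad∎$$

### 4.3 Hyperbolic and CAT(0) groups

Let $G$ be torsion-free. For $g\ne1$, let $\operatorname{Comm}(g)$ be the subgroup of all $x$ such that $x\langle g\rangle x^{-1}\cap\langle g\rangle\ne\{1\}$. Call $G$ *split* if, for every $g\ne1$ and every finitely generated group $\Lambda$ with $g\in\Lambda\le\operatorname{Comm}(g)$, some homomorphism $\Lambda\to\mathbb R$ is nonzero at $g$.

**Proposition 15.** *Every split torsion-free group satisfies Tao's inequality.*

*Proof.* The case $n=1$ is Theorem 3 with $d=1$. Let $n\ge2$ and suppose that $H(X)$ is large. We may assume that $\Delta_n(X)\le\frac12\log\frac{n+1}n$, so that (15) holds. The group $\Gamma$ is torsion-free and nilpotent, of Hirsch length at most one, and it is nontrivial once $H(X)>C$. Hence $\Gamma=\langle g\rangle$ with $g\ne1$.

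Let $\rho=\mathbb P(X\notin\operatorname{Comm}(g))$. If $x\notin\operatorname{Comm}(g)$, the map $y\mapsto yx\Gamma$ is injective on every left coset of $\Gamma$, so $H(Xx\Gamma)\ge H(X\mid X\Gamma)$. Therefore
$$C\ge H(S_n\Gamma)\ge H(X_{n-1}X_n\Gamma\mid X_n)\ge\rho\,(H(X)-C).$$
Thus $\rho\to0$ as $H(X)\to\infty$.

Let $X'$ be $X$ conditioned to lie in $\operatorname{Comm}(g)$. The conditioning event is determined by $X\Gamma$. For $x\notin\operatorname{Comm}(g)$ we have $x\Gamma\cap\Gamma x=\{x\}$. So the complementary event contributes at most $H(\Gamma X)\le C$ to $H(X\mid X\Gamma)$, and
$$H(X'\mid X'\Gamma)\ge H(X)-2C.$$

Let $\Lambda$ be generated by $g$ and the support of $X'$, and choose a homomorphism $\varphi:\Lambda\to\mathbb R$ with $\varphi(g)\ne0$. It is injective on each coset of $\Gamma$, so $H(\varphi(X'))\ge H(X)-2C$. By Theorem 1,
$$\Delta_n(X')\ge\Delta_n(\varphi(X'))\ge\frac12\log\frac{n+1}n-o(1).$$
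Finally, apply (8) with $J$ the indicator that $X_1,\dots,X_{n+1}$ all lie in $\operatorname{Comm}(g)$. This gives
$$\Delta_n(X)\ge(1-\rho)^{n+1}\Delta_n(X')-h_2\bigl((1-\rho)^{n+1}\bigr),$$
and (3) follows. ∎

*Proof of Theorem 6, part 3.* In a torsion-free hyperbolic group, $\operatorname{Comm}(g)$ is infinite cyclic for every $g\ne1$ (see [4, Chapter III.Γ]). Such a group is therefore split.

Let $G$ be a torsion-free CAT(0) group. If it contains the Klein bottle group, part 2 applies. Suppose that it does not. Every $g\ne1$ is a hyperbolic isometry. Its translation length $|g|>0$ is invariant under conjugation and satisfies $|g^p|=|p|\,|g|$ [4, Chapter II.6]. So a relation $xg^px^{-1}=g^q$ with $p\ne0$ forces $q=\pm p$.

Suppose that $xux^{-1}=u^{-1}$ with $u\ne1$. If $u^ax^b=1$, then $u^a$ commutes with $x$, which gives $a=0$ and then $b=0$. Thus $\langle u,x\rangle$ would be the Klein bottle group. Hence $q=p$.

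It follows that every finitely generated $\Lambda$ with $g\in\Lambda\le\operatorname{Comm}(g)$ centralizes some power $u=g^p\ne1$. By [4, Theorem II.6.8], the union of the axes of $u$ is isometric to a product $Y\times\mathbb R$. Isometries commuting with $u$ preserve this product and act on the factor $\mathbb R$ by translations, and $u$ translates by $|u|>0$. This defines a homomorphism $\Lambda\to\mathbb R$ which is nonzero at $g$. So $G$ is split, and Proposition 15 applies. ∎

## 5 Concluding Remark and Open Question

Our error terms are not effective, because they depend on the constant in Theorem 14. Definition 2 also places no restriction on the size of finite subgroups, so the results give no information about walks on finite groups. We have proved that the constant in (5) is optimal only when $n$ divides $d$. For $d=1$ and even $n$, Theorems 3 and 6 show that the optimal constant is at least $\frac{\log2}{2n}$ and strictly less than $\frac12\log\frac{n+1}n$.

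By Section 4, a counterexample to (3) in a torsion-free group must be almost entirely supported in the commensurator of a cyclic subgroup. The argument of Proposition 15 stops when that cyclic subgroup is killed by every homomorphism to $\mathbb R$. This happens for the centre of the discrete Heisenberg group, and we do not know whether (3) holds there.

**Question 16.** Does every torsion-free group without a Klein bottle subgroup satisfy Tao's inequality? In particular, does the discrete Heisenberg group?

## References

[1] S. Artstein, K. Ball, F. Barthe and A. Naor. Solution of Shannon's problem on the monotonicity of entropy. *J. Amer. Math. Soc.* 17 (2004), 975–982.

[2] Y. Bilu. Structure of sets with small sumset. *Astérisque* 258 (1999), 77–108.

[3] E. Breuillard, B. Green and T. Tao. The structure of approximate groups. *Publ. Math. IHÉS* 116 (2012), 115–221.

[4] M. Bridson and A. Haefliger. *Metric Spaces of Non-Positive Curvature.* Springer, 1999.

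[5] E. Croot and O. Sisask. A probabilistic technique for finding almost-periods of convolutions. *Geom. Funct. Anal.* 20 (2010), 1367–1396.

[6] N. El Fartass, L. Gavalakis and I. Kontoyiannis. Quantitative stability for Tao's entropy power inequality in $\mathbb Z^d$. arXiv:2612.09028, 2026.

[7] M. Fradelizi, L. Gavalakis and M. Rapaport. On the monotonicity of discrete entropy for log-concave random vectors on $\mathbb Z^d$. arXiv preprint, 2024.

[8] L. Gavalakis. Approximate discrete entropy monotonicity for log-concave sums. *Combin. Probab. Comput.* 33 (2024), 196–209.

[9] L. Gavalakis, M. K. Goh and I. Kontoyiannis. Entropy lower bounds and sum-product phenomena. arXiv:2604.20233, 2026.

[10] L. Gavalakis, I. Kontoyiannis, S. M. Sriramu and A. Wagner. Entropy power inequalities in compact groups. arXiv:2608.22534, 2026.

[11] B. Green and T. Tao. Compressions, convex geometry and the Freiman–Bilu theorem. *Q. J. Math.* 57 (2006), 495–504.

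[12] T. S. Han and S. Verdú. Approximation theory of output statistics. *IEEE Trans. Inform. Theory* 39 (1993), 752–772.

[13] Y. Jing, C.-M. Tran and R. Zhang. A nonabelian Brunn–Minkowski inequality. *Geom. Funct. Anal.* 33 (2023).

[14] V. Kaimanovich and A. Vershik. Random walks on discrete groups: boundary and entropy. *Ann. Probab.* 11 (1983), 457–490.

[15] A. Klein and B. Russo. Sharp inequalities for Weyl operators and Heisenberg groups. *Math. Ann.* 235 (1978), 175–194.

[16] G. P. Leonardi and S. Masnou. On the isoperimetric problem in the Heisenberg group $\mathbb H^n$. *Ann. Mat. Pura Appl.* 184 (2005), 533–553.

[17] Z. Liu. Shannon's problem on the monotonicity of entropy and a conjecture of Tao. arXiv:2609.00399, 2026.

[18] M. Madiman and A. Barron. Generalized entropy power inequalities and monotonicity properties of information. *IEEE Trans. Inform. Theory* 53 (2007), 2317–2329.

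[19] M. Madiman, P. Nayar and T. Tkocz. Two remarks on generalized entropy power inequalities. In *Geometric Aspects of Functional Analysis*, Lecture Notes in Math., Springer, 2020.

[20] S. Sadov. Lower bound for cyclic sums of Diananda type. *Arch. Math.* 106 (2016).

[21] T. Satomi. Inequality on the optimal constant of Young's convolution inequality for locally compact groups and their closed subgroups. *Ann. Mat. Pura Appl.* 203 (2024).

[22] A. J. Stam. Some inequalities satisfied by the quantities of information of Fisher and Shannon. *Inform. Control* 2 (1959), 101–112.

[23] T. Tao. Product set estimates for non-commutative groups. *Combinatorica* 28 (2008), 547–594.

[24] T. Tao. Sumset and inverse sumset theory for Shannon entropy. *Combin. Probab. Comput.* 19 (2010), 603–639.

[25] H. Wang. Sharp high-entropy bounds for sums of independent discrete random variables. arXiv:2609.21459, 2026.
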